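\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\MM}{\overline{M}}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\un}{\underline}

\title{On the Shafarevich maps of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

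\begin{document}

\begin{abstract}
We determine the Shafarevich maps of the moduli space $M_g$ of complex curves of genus $g\geq 3$. The map attached to an infinite quotient of the mapping class group is always birational, whether or not the quotient is linear. Equivalently, the monodromy of a non-isotrivial family containing a very general curve normally generates a subgroup of finite index. We deduce density and finite index theorems for these monodromy groups.
\end{abstract}

\maketitle

\section{Introduction}

The orbifold fundamental group of the moduli space $M_g$ of smooth complex curves of genus $g\geq 3$ is the mapping class group $\Mod_g$. Every algebraic family of such curves therefore has a monodromy group $\Lambda\subseteq \Mod_g$. Call a curve \emph{very general} if its moduli point lies on no proper closed subvariety of $M_g$ defined over $\Qb$. One expects $\Lambda$ to be large as soon as the family is non-isotrivial and one of its fibres is very general.

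The work of Campana \cite{Cam} and Koll\'ar \cite{Kol1,Kol2} gives a way to measure this. To each quotient $Q$ of $\Mod_g$ it attaches a rational fibration of $M_g$, the \emph{Shafarevich map}. Its very general fibres are the largest subvarieties whose monodromy has finite image in $Q$.

\begin{question}\label{Q:1}
What are the Shafarevich maps of $M_g$?
\end{question}

For the moduli space of abelian varieties, the analogous question is answered by the normal subgroup theorem: a normal subgroup of $\operatorname{Sp}_{2g}(\bbZ)$ is either central or of finite index. Nothing similar holds for $\Mod_g$, since every countable group embeds in one of its quotients \cite{DGO}.

On the geometric side, Gibney--Keel--Morrison \cite{GKM} proved that the Deligne--Mumford compactification $\MM_g$ has no non-trivial fibration onto a projective variety. This concerns morphisms, whereas a Shafarevich map is in general only rational. Eyssidieux--Funar raised the Shafarevich problem for the orbifold compactifications of $M_g$ in \cite{EF1}. In \cite{EF2}, which is the closest work to ours, they combine \cite{GKM} with the existence of Shafarevich \emph{morphisms} for linear representations. They obtain that a finite-dimensional unitary representation of $\Mod_g$ with infinite image remains infinite on the monodromy of every non-isotrivial family. Their conclusion covers special families too, but the method requires a linear group.

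Here we answer Question \ref{Q:1} for all quotients. The answer leads to a finer question.

\begin{question}\label{Q:2}
Does a non-isotrivial family with a very general fibre have monodromy of finite index in $\Mod_g$?
\end{question}

A related finite index theorem, for the image in $\operatorname{Sp}_{2g}(\widehat{\bbZ})$ of the monodromy of an arbitrary divisor, is due to Hain \cite{Hai}.

\subsection{Overview of the results}

Throughout the paper we work over $\bbC$ and assume that $g\geq 3$.

\begin{theorem}[Theorem \ref{T:sh}]\label{T:main}
\noindent
\begin{enumerate}
\item The Shafarevich map of $M_g$ attached to a quotient $Q$ of $\Mod_g$ is constant if $Q$ is finite, and birational if $Q$ is infinite.
\item Let $\Lambda$ be the monodromy group of a non-isotrivial family of curves of genus $g$ with a very general fibre. Then the normal closure of $\Lambda$ has finite index in $\Mod_g$.
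\end{enumerate}
\end{theorem}

For instance, the orbifold $\overline{\mathcal M}_g[\mathbf k]$ of \cite{EF1} has as fundamental group a quotient of $\Mod_g$ by powers of Dehn twists. By Theorem \ref{T:main}, for every choice of the exponents $\mathbf k$ this group is either finite or generically large in the sense of \cite{Kol2}.

The proof moves the problem to the boundary of $\MM_g$, and it has two parts. The geometric part (Propositions \ref{P:boundary} and \ref{P:stab}) shows that positive-dimensional fibres of a Shafarevich map must reach the boundary. As a result, the stabiliser of some simple closed curve has image of finite index in $Q$. The algebraic part (Proposition \ref{P:group}) shows that this happens only when $Q$ is finite. It rests on the relation among Dehn twists carried by one of the one-dimensional boundary strata, namely a lantern relation.

\begin{cor}[Corollary \ref{C:dense}]
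Let $\Lambda$ be as in Theorem \ref{T:main}.
\begin{enumerate}
\item If a homomorphism from $\Mod_g$ to a connected linear algebraic group, or to a connected Hausdorff topological group, has dense image, then so does its restriction to $\Lambda$.
\item The group $\Lambda$ surjects onto every infinite simple quotient of $\Mod_g$, and onto all but finitely many of its finite simple quotients.
\end{enumerate}
\end{cor}

We answer Question \ref{Q:2} only in part. The answer is positive for the general fibre of any rational fibration of $M_g$. More generally, it is positive for the general member of a covering family with fewer than $2^{g-1}(2^g-1)$ members through a general point (Corollary \ref{C:index}). Without such a restriction the answer is negative for $g=3,4,5$ (Example \ref{E:Prym}), so the normal closure cannot be omitted from Theorem \ref{T:main}. We do not know the unrestricted answer for $g\geq 6$.

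\section{Preliminaries: fundamental groups, Dehn twists and divisors of $M_g$}\label{S:prel}

This section collects the known results that enter the proof. Varieties are irreducible, and fundamental groups refer to the analytic topology. We omit base points, so images of fundamental groups are defined up to conjugacy. The \emph{core} of a subgroup is the intersection of its conjugates. It has finite index whenever the subgroup does.

\begin{fact}\label{F:pi}
\noindent
\begin{enumerate}[(i)]
\item \label{F:pi1} Let $X$ be a connected normal complex space and let $X^\circ$ be the complement of a proper closed analytic subset. Then $X^\circ$ is connected and $\pi_1(X^\circ)\to\pi_1(X)$ is surjective.
\item \label{F:pi2} A dominant morphism of varieties $X\to T$ is a topological fibre bundle over a dense Zariski open subset of $T$.
\item \label{F:pi3} If moreover $X$ and $T$ are normal, then the image of $\pi_1(X)\to\pi_1(T)$ has finite index. This index is at most the number of irreducible components of the general fibre.
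\end{enumerate}
\end{fact}

See \cite[Chap.~2]{Kol2} for \eqref{F:pi1} and \cite[Cor.~5.1]{Ver} for \eqref{F:pi2}. Part \eqref{F:pi3} follows from these and the homotopy sequence of a bundle.

Write $M_g=\mathcal T_g/\Mod_g$, where $\mathcal T_g$ is the Teichm\"uller space. Let $M_g^\circ\subset M_g$ be the smooth dense open subset of curves without non-trivial automorphisms. Its preimage in $\mathcal T_g$ is a connected Galois covering with group $\Mod_g$, so there is a surjection $\pi_1(M_g^\circ)\to\Mod_g$.

By a \emph{family} we mean a smooth projective family of curves of genus $g$ over a smooth variety $B$. Its \emph{monodromy group} is the image of $\pi_1(B)$ in $\Mod_g$. It is \emph{non-isotrivial} if $B\to M_g$ is not constant.

\begin{definition}
Let $q:\Mod_g\to Q$ be a surjective homomorphism. A normal variety $Z$ with a morphism to $M_g^\circ$ is \emph{$q$-finite} if $\pi_1(Z)$ has finite image in $Q$. A subvariety of $M_g^\circ$ is $q$-finite if its normalisation is.
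\end{definition}

Koll\'ar constructs a Shafarevich map for every normal variety, proper or not, and every normal subgroup of its fundamental group. For $M_g^\circ$ his theorem reads as follows.

\begin{theorem}[{\cite[Thm.~4.1]{Kol1}, \cite[Thm.~3.6]{Kol2}}]\label{T:Kol}
Let $q:\Mod_g\to Q$ be surjective. There exist a dominant rational map
$$\sh_q:M_g^\circ\dashrightarrow Y$$
with irreducible general fibre, and a countable union $\Xi$ of proper closed subvarieties of $M_g^\circ$ containing the indeterminacy locus, with the following property. A closed subvariety $Z\subseteq M_g^\circ$ not contained in $\Xi$ is contracted to a point by $\sh_q$ if and only if it is $q$-finite.
\end{theorem}

We call $\sh_q$ the Shafarevich map of $M_g$ attached to $q$.

Next, let $\Sigma$ be a closed oriented surface of genus $g$. Curves on $\Sigma$ are always essential, simple and closed, and are taken up to isotopy. We write $T_c$ for the Dehn twist along $c$, and $\Stab(c)$ for the stabiliser of $c$ in $\Mod_g$.

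\begin{fact}[{\cite[Chaps.~1--5]{FM}}]\label{F:Mod}
\noindent
\begin{enumerate}[(i)]
\item \label{F:Mod1} The group $\Mod_g$ is finitely generated and perfect. The twists along non-separating curves form a single conjugacy class, and they generate $\Mod_g$.
\item \label{F:Mod2} The group $\Stab(c)$ centralises $T_c$. Conversely, let $c_1,\dots,c_r$ be distinct disjoint curves and let $k_1,\dots,k_r$ be non-zero integers. Then any element commuting with $\prod T_{c_i}^{k_i}$ permutes the $c_i$.
\item \label{F:Mod3} If $c$ is separating, then the mapping classes supported on the two sides of $c$ form two commuting subgroups. Their product has index at most two in $\Stab(c)$.
\end{enumerate}
\end{fact}

The following configuration is the one commonly used to prove that $\Mod_g$ is perfect, see \cite{Har} and \cite[Sec.~5.1]{FM}.

\begin{lemma}\label{L:lantern}
There are non-separating curves $a,b_1,\dots,b_6$ on $\Sigma$ such that:
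\begin{enumerate}[(i)]
\item \label{L:lantern1} $T_a$ belongs to the subgroup generated by $T_{b_1},\dots,T_{b_6}$;
\item \label{L:lantern2} for every separating curve $c$ and every $i$, some curve in the $\Mod_g$-orbit of $c$ has $a$ on one side and $b_i$ on the other.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $g\geq 3$, there is a four-holed sphere in $\Sigma$ with connected complement. Let $a,b_1,b_2,b_3$ be its boundary curves. The lantern relation gives three curves $b_4,b_5,b_6$ in its interior such that
$$T_aT_{b_1}T_{b_2}T_{b_3}=T_{b_4}T_{b_5}T_{b_6}.$$
This proves \eqref{L:lantern1}.

Each $b_i$ is disjoint from $a$, and $\Sigma\setminus(a\cup b_i)$ is connected. Indeed, after cutting along $a$ and $b_i$, every piece of the four-holed sphere is still attached to the complement along one of $b_1,b_2,b_3$. By the classification of surfaces, $\Mod_g$ acts transitively on ordered pairs of disjoint curves with connected complement. We obtain such a pair by choosing one non-separating curve on each side of $c$, and \eqref{L:lantern2} follows.
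\end{proof}

We will use two descriptions of local monodromy. Set $\partial:=\MM_g\setminus M_g$.

\begin{lemma}\label{L:local}
\noindent
\begin{enumerate}[(i)]
\item \label{L:local1} Every point of $M_g$ has a connected analytic neighbourhood $O$ such that $\pi_1(O\cap M_g^\circ)$ has finite image in $\Mod_g$.
\item \label{L:local2} Consider a holomorphic map from a disc to $\MM_g$ which sends the origin to $\partial$ and the punctured disc to $M_g^\circ$. Then some positive power of the monodromy around the origin has the form $\prod_{i=1}^r T_{c_i}^{k_i}$. Here $r\geq 1$, the curves $c_i$ are distinct and disjoint, and $k_i\neq 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part \eqref{L:local1} holds because $\Mod_g$ acts properly discontinuously on $\mathcal T_g$. In \eqref{L:local2}, after shrinking the disc and making a base change $t\mapsto t^e$, the map is induced by a family of stable curves with singular central fibre. The assertion is then the Picard--Lefschetz formula, the $c_i$ being the vanishing cycles \cite[Chap.~X, Sec.~9]{ACG}.
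\end{proof}

The last ingredient is a well-known consequence of Harer's computation of the Picard group.

\begin{lemma}\label{L:meet}
Every prime divisor of $M_g$ meets every complete subvariety of $M_g$ of positive dimension.
\end{lemma}
\begin{proof}
The variety $M_g$ is normal and $\bbQ$-factorial, and its rational Picard group is generated by the Hodge class $\lambda$, see \cite{Har,AC}. The class $\lambda$ has positive degree on every complete curve in $M_g$. Hence a prime divisor $D$ which misses a complete curve has trivial rational class. A multiple of $D$ is then the divisor of a non-constant regular function on $M_g$.

No such function exists. Indeed, for $g\geq 3$ the normalised Satake compactification of $M_g$ is projective, with boundary of codimension at least two.
\end{proof}

\section{The stabiliser of a curve in a quotient of $\Mod_g$}\label{S:group}

In this section we prove the group-theoretic half of Theorem \ref{T:main}.

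\begin{proposition}\label{P:group}
Let $q:\Mod_g\to Q$ be surjective. Suppose that $q(\Stab(c))$ has finite index in $Q$ for some curve $c$ on $\Sigma$. Then $Q$ is finite.
\end{proposition}
\begin{proof}
Write $t_b:=q(T_b)$ for any curve $b$. By Fact \ref{F:Mod}\eqref{F:Mod1}, the group $Q$ is finitely generated and perfect. Moreover:
\begin{equation}\label{E:central}
\text{a normal subgroup of $Q$ centralising $t_b$, with $b$ non-separating, is central.}
\end{equation}
Indeed, such a subgroup centralises all the conjugates of $t_b$, and these generate $Q$.

\medskip
\un{Step I}: The proposition holds if $c$ is non-separating.

The core of $q(\Stab(c))$ has finite index, and it is central by \eqref{E:central}. By Schur's theorem, a group whose centre has finite index has finite commutator subgroup. As $Q$ is perfect, it is finite.

\medskip
From now on $c$ is separating. Take $a,b_1,\dots,b_6$ as in Lemma \ref{L:lantern}. For each $i$, choose a curve $c_i$ in the orbit of $c$ separating $a$ from $b_i$. Let $A_i\subseteq Q$ be the image of the group of mapping classes supported on the side of $c_i$ containing $a$. Let $B_i\subseteq Q$ be the corresponding image for the other side. By Fact \ref{F:Mod}\eqref{F:Mod3}:
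\begin{enumerate}[(a)]
\item \label{i:a} $A_i$ and $B_i$ commute, and $A_iB_i$ has finite index in $Q$;
\item \label{i:b} $A_i$ centralises $t_{b_i}$, and $B_i$ centralises $t_a$.
\end{enumerate}
By \eqref{i:a}, the multiplication $A_i\times B_i\to Q$ is a homomorphism with image of finite index. Hence, for every subgroup $Q'\subseteq Q$ of finite index,
\begin{equation}\label{E:product}
(A_i\cap Q')(B_i\cap Q')\ \text{ has finite index in } Q'.
\end{equation}

\medskip
\un{Step II}: The group $Q$ is virtually nilpotent.

Let $Q_0$ be the core of $\bigcap_i A_iB_i$. Set $A_i^0:=A_i\cap Q_0$ and $B_i^0:=B_i\cap Q_0$. These subgroups are normal in $Q_0$, because $A_i$ and $B_i$ are normal in $A_iB_i$. Consider the normal subgroup
$$P:=(A_1^0\cap\dots\cap A_6^0)\cdot B_1^0\cdots B_6^0$$
of $Q_0$. Each $B_i^0$ centralises $t_a$ by \eqref{i:b}. The first factor centralises all the $t_{b_i}$, so it centralises $t_a$ by Lemma \ref{L:lantern}\eqref{L:lantern1}. Thus $P$ centralises $t_a$.

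Let $\overline{A}_i$ be the image of $A_i^0$ in $Q_0/P$. It has finite index by \eqref{E:product}. Since the $A_i^0$ are normal in $Q_0$, we have
$$[A_1^0,[A_2^0,\dots,[A_5^0,A_6^0]\dots]]\subseteq A_1^0\cap\dots\cap A_6^0\subseteq P.$$
Therefore the sixth term of the lower central series of $\bigcap_i\overline{A}_i$ is trivial. This shows that $Q_0/P$ is virtually nilpotent.

The subgroup $P$ has finitely many conjugates in $Q$. Each of them is normal in $Q_0$, with virtually nilpotent quotient. If $P_0$ denotes their intersection, then $Q_0/P_0$ embeds in a finite product of virtually nilpotent groups. Hence $Q/P_0$ is virtually nilpotent. By \eqref{E:central} the subgroup $P_0$ is central in $Q$, so $Q$ is virtually nilpotent as well.

\medskip
\un{Step III}: If $Q_1\subseteq Q$ is normal of finite index, then $H_1(Q_1,\bbQ)=0$.

The group $Q$ acts by conjugation on $H:=H_1(Q_1,\bbQ)$, through the finite group $Q/Q_1$. By \eqref{E:product}, the images of $A_i\cap Q_1$ and $B_i\cap Q_1$ span $H$. By \eqref{i:b}, the first image is fixed by $t_{b_i}$ and the second by $t_a$. These two elements commute, and so
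$$(t_{b_i}-1)(t_a-1)=0\quad\text{on } H,\qquad i=1,\dots,6.$$
Thus every $t_{b_i}$ acts trivially on the subspace $(t_a-1)H$. By Lemma \ref{L:lantern}\eqref{L:lantern1}, so does $t_a$, which means that $(t_a-1)^2=0$.

As $t_a$ acts with finite order, it acts trivially on $H$. Its conjugates generate $Q$, so $Q$ acts trivially. Since $Q/Q_1$ is finite, the space of coinvariants $H_Q$ equals $H_1(Q,\bbQ)$. We conclude that $H=H_Q=H_1(Q,\bbQ)=0$.

\medskip
\un{Step IV}: The group $Q$ is finite.

By Step II, there is a nilpotent normal subgroup $Q_1\subseteq Q$ of finite index. It is finitely generated, and its abelianisation is finite by Step III. A nilpotent group with finite abelianisation is finite, so $Q_1$ and $Q$ are finite.
\end{proof}

\section{Shafarevich maps as birational maps}\label{S:sh}

We now turn to the geometry, with the goal of proving the following statement.

\begin{theorem}\label{T:sh}
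\noindent
\begin{enumerate}
\item \label{T:sh1} Let $q:\Mod_g\to Q$ be surjective. Then $\sh_q$ is constant if $Q$ is finite, and birational if $Q$ is infinite.
\item \label{T:sh2} The monodromy group of a non-isotrivial family with a very general fibre has normal closure of finite index in $\Mod_g$.
\end{enumerate}
\end{theorem}

We begin with a lemma which says that, when the fibres of a morphism have finite monodromy, almost all the monodromy is visible near a multisection. Arguments of this kind go back to Nori \cite{Nor} and are used throughout \cite{Kol2}.

\begin{lemma}\label{L:multi}
Let $W\to T$ be a dominant morphism of smooth varieties, let $W^\circ\subseteq W$ be a dense Zariski open subset, and let $r:\pi_1(W^\circ)\to Q$ be a homomorphism. Assume that the general fibre of $W^\circ\to T$ is irreducible and that its fundamental group has finite image in $Q$.

Let $V\subseteq W$ be a connected analytic open subset containing a smooth locally closed subvariety $R$ which dominates $T$. Then the image of $\pi_1(V\cap W^\circ)$ in $Q$ has finite index in $r(\pi_1(W^\circ))$.
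\end{lemma}
\begin{proof}
By Fact \ref{F:pi}\eqref{F:pi1}, restricting everything over a dense Zariski open subset of $T$ preserves the hypotheses and does not change the two images. So we may assume that $W^\circ\to T$ is a topological bundle. The kernel $K$ of $\pi_1(W^\circ)\to\pi_1(T)$ is then the image of the fundamental group of a fibre. Hence $r(K)$ is finite.

Since $V$ contains $R$, the image of $\pi_1(V)$ in $\pi_1(T)$ has finite index by Fact \ref{F:pi}\eqref{F:pi3}. The map $\pi_1(V\cap W^\circ)\to\pi_1(V)$ is surjective by Fact \ref{F:pi}\eqref{F:pi1}. Therefore $K$ and the image of $\pi_1(V\cap W^\circ)$ generate a subgroup of finite index in $\pi_1(W^\circ)$. The lemma follows because $K$ is normal and $r(K)$ is finite.
\end{proof}

Fix a surjection $q:\Mod_g\to Q$. We may take the target $Y$ of $\sh_q$ to be smooth and projective. Resolving the indeterminacy gives morphisms
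$$\MM_g\xleftarrow{\ \nu\ }X\xrightarrow{\ \phi\ }Y,$$
with $X$ smooth and projective and $\nu$ birational.

Choose a dense affine open subset $U\subset X$ which $\nu$ maps isomorphically onto an open subset of $M_g^\circ$ where $\sh_q$ is defined. Then $X\setminus U$ is a divisor, and $\pi_1(U)\to Q$ is surjective. The subset $\nu^{-1}(\partial)\subseteq X\setminus U$ is also a divisor, because $\partial$ is $\bbQ$-Cartier.

Finally, choose a dense open subset $Y'\subseteq Y$ over which $\phi$ is smooth with irreducible fibres and $\phi|_U$ is a topological bundle with non-empty fibres. Some fibre of this bundle has image not contained in $\Xi$, and so it is $q$-finite by Theorem \ref{T:Kol}. By local triviality,
\begin{equation}\label{E:fibres}
U\cap\phi^{-1}(y)\ \text{ is $q$-finite for every } y\in Y'.
\end{equation}

\begin{proposition}\label{P:boundary}
If $\dim Y<3g-3$, then some irreducible component of $\nu^{-1}(\partial)$ dominates $Y$.
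\end{proposition}
\begin{proof}
This is clear if $Y$ is a point. Assume that $\dim Y>0$ and that no component dominates $Y$. After shrinking $Y'$, we have $\nu(\phi^{-1}(Y'))\subseteq M_g$.

Pick $u\in U\cap\phi^{-1}(Y')$ with $\nu(u)\notin\Xi$, and set $y:=\phi(u)$ and $F:=\phi^{-1}(y)$. Then $\nu(F)$ is a complete subvariety of $M_g$, of dimension $3g-3-\dim Y>0$.

\medskip
\un{Claim}: $\nu^{-1}(\nu(F))=F$.

\medskip
Let us first derive a contradiction from the claim. Choose a prime divisor $H\subset Y$ which meets $Y'$ and does not contain $y$. Let $D$ be the closure of $\phi^{-1}(H\cap Y')$. It is a prime divisor of $X$ which meets $U$ and is disjoint from $F$. By the claim, $\nu(D)\cap M_g$ is a prime divisor of $M_g$ disjoint from $\nu(F)$. This contradicts Lemma \ref{L:meet}.

It remains to prove the claim. Suppose that $\nu^{-1}(x)\not\subseteq F$ for some $x\in\nu(F)$. Since $\MM_g$ is normal, the projective scheme $\nu^{-1}(x)$ is connected. Hence it has an irreducible component which meets $F$ without being contained in $F$. In this component we choose an irreducible curve $C$ with the same two properties. In particular, $\phi(C)$ is a curve through $y$.

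Let $T$ be the normalisation of $C\cap\phi^{-1}(Y')$. Put
$$W:=X\times_YT,\qquad W^\circ:=j^{-1}(U),$$
where $j:W\to X$ is the projection. The morphism $W\to T$ is smooth with irreducible fibres, so $W$ is a smooth variety. The map $T\to C\subset X$ defines a section $R\subset W$ with $\nu(j(R))=\{x\}$.

As $x\in M_g$, we can take a neighbourhood $O$ of $x$ as in Lemma \ref{L:local}\eqref{L:local1}. Let $V$ be the connected component of $(\nu\circ j)^{-1}(O)$ containing $R$. Then $V\cap W^\circ$ maps into $O\cap M_g^\circ$, so its fundamental group has finite image in $Q$. By \eqref{E:fibres} and Lemma \ref{L:multi}, the variety $W^\circ$ is $q$-finite.

Let $Z$ be the closure of $\nu(j(W^\circ))$ in $M_g^\circ$. The variety $W^\circ$ dominates the normalisation of $Z$, so $Z$ is $q$-finite by Fact \ref{F:pi}\eqref{F:pi3}. Moreover $Z\not\subseteq\Xi$, since $j(W)$ contains $F$ and hence $Z$ contains $\nu(u)$. By Theorem \ref{T:Kol}, the map $\sh_q$ contracts $Z$ to a point. But $\sh_q$ maps $Z$ dominantly to the curve $\phi(C)$. This contradiction proves the claim.
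\end{proof}

\begin{proposition}\label{P:stab}
Suppose that some irreducible component $E$ of $\nu^{-1}(\partial)$ dominates $Y$. Then $q(\Stab(c))$ has finite index in $Q$ for some curve $c$ on $\Sigma$.
\end{proposition}
\begin{proof}
Let $R\subseteq E$ be the dense open subset where the reduced divisor $X\setminus U$ is smooth. Choose a tubular neighbourhood $V$ of $R$ in $X$ such that $V\cap U=V\setminus R$. Denote by $G\subseteq\Mod_g$ the image of $\pi_1(V\setminus R)$. By \eqref{E:fibres} and Lemma \ref{L:multi}, applied to $\phi:X\to Y$ and $U$, the subgroup $q(G)$ has finite index in $Q$.

The space $V\setminus R$ is homotopy equivalent to an oriented circle bundle over $R$. So a small loop around $R$ is central in its fundamental group. This loop bounds a holomorphic disc transverse to $R$, whose centre is mapped to $\partial$.

By Lemma \ref{L:local}\eqref{L:local2}, the group $G$ therefore centralises an element $\prod_{i=1}^rT_{c_i}^{k_i}$ with $r\geq1$ and $k_i\neq 0$. By Fact \ref{F:Mod}\eqref{F:Mod2}, it permutes the curves $c_i$. Hence a subgroup of finite index in $G$ is contained in $\Stab(c_1)$, and we take $c=c_1$.
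\end{proof}

To pass from Shafarevich maps to individual families, we use a standard spreading out argument. Its last assertion is a case of Koll\'ar's observation that monodromy groups of subvarieties through a very general point are normal in subgroups of finite index \cite[Chap.~2]{Kol2}.

\begin{lemma}\label{L:spread}
Let $\Lambda$ be the monodromy group of a non-isotrivial family with a very general fibre. There are a subgroup $\Lambda_0\subseteq\Lambda$ and morphisms of smooth varieties
$$S\longleftarrow\mathcal B\xrightarrow{\ m\ }M_g^\circ$$
with the following properties:
\begin{enumerate}[(i)]
\item $\mathcal B\to S$ is smooth and is a topological bundle, whose fibres are connected curves;
\item $m$ is dominant, and it is non-constant on every fibre of $\mathcal B\to S$;
\item the monodromy group of every fibre is conjugate to $\Lambda_0$.
\end{enumerate}
Moreover, the normaliser of $\Lambda_0$ has finite index in $\Mod_g$.
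\end{lemma}
\begin{proof}
In the base of the family, choose a curve which passes through the very general fibre and is not contracted in $M_g$. Normalise it and remove the finitely many points lying outside $M_g^\circ$. We obtain a smooth curve $B$ with a non-constant morphism to $M_g^\circ$, whose image contains a very general point. Let $\Lambda_0\subseteq\Lambda$ be its monodromy group.

The smooth completion $\overline B$, the points of $\overline B\setminus B$ and the morphism $B\to M_g^\circ$ are defined over a finitely generated $\Qb$-subalgebra $A\subset\bbC$. After localising $A$, we may assume that $S:=\operatorname{Spec}A$ is smooth. We may also assume that these data extend to a smooth projective $S$-curve with geometrically connected fibres, disjoint sections with complement $\mathcal B$, and a $\Qb$-morphism $m:\mathcal B\to M_g^\circ$. The closure of the image of $m$ is defined over $\Qb$ and contains a very general point. So $m$ is dominant.

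Now extend scalars from $\Qb$ to $\bbC$. Both $S$ and $\mathcal B$ remain irreducible, and $\mathcal B\to S$ is a topological bundle by Ehresmann's theorem. Its fibre over the point given by $A\subset\bbC$ is $B$. After replacing $S$ with a Zariski neighbourhood of this point, $m$ is non-constant on every fibre. This gives (i), (ii) and (iii).

Finally, the image of $\pi_1(B)$ is normal in $\pi_1(\mathcal B)$, and the image of $\pi_1(\mathcal B)$ in $\Mod_g$ has finite index by Fact \ref{F:pi}\eqref{F:pi3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sh}]
Part \eqref{T:sh1}: if $Q$ is finite, then $M_g^\circ$ is $q$-finite and $\sh_q$ is constant. If $\dim Y<3g-3$, then Propositions \ref{P:boundary}, \ref{P:stab} and \ref{P:group} show that $Q$ is finite. Hence for infinite $Q$ the map $\sh_q$ is generically finite. Its general fibre is irreducible, so it is birational.

Part \eqref{T:sh2}: let $q:\Mod_g\to Q$ be the quotient by the normal closure of the monodromy group. Take $\mathcal B\to S$ and $m$ as in Lemma \ref{L:spread}. Every fibre of $\mathcal B\to S$ is $q$-finite, and so is the closure of its image, by Fact \ref{F:pi}\eqref{F:pi3}. These closures are curves which cover a dense open subset of $M_g^\circ$. Those not contained in $\Xi$ are contracted by $\sh_q$. Thus $\sh_q$ is not birational, and $Q$ is finite by part \eqref{T:sh1}.
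\end{proof}

\subsection{Explicit consequences for monodromy groups}

We finish by turning the statement about normal closures into statements about the monodromy groups themselves.

\begin{cor}\label{C:dense}
Let $\Lambda$ be the monodromy group of a non-isotrivial family with a very general fibre.
\begin{enumerate}
\item \label{C:dense1} Let $G$ be a connected Hausdorff topological group, or a connected linear algebraic group over an algebraically closed field with its Zariski topology. If $\rho:\Mod_g\to G$ has dense image, then $\rho(\Lambda)$ is dense in $G$.
\item \label{C:dense2} There is a normal subgroup $K\subseteq\Mod_g$ of finite index such that $\Lambda$ surjects onto every simple quotient of $\Mod_g$ which does not factor through $\Mod_g/K$.
\end{enumerate}
\end{cor}
\begin{proof}
Take $\Lambda_0\subseteq\Lambda$ as in the proof of Lemma \ref{L:spread}. It is itself the monodromy group of a non-isotrivial family with a very general fibre. Let $\Gamma$ be the core of its normaliser and let $N$ be its normal closure. Both have finite index, by Lemma \ref{L:spread} and Theorem \ref{T:sh}.

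Part \eqref{C:dense1}: a connected group has no proper closed subgroup of finite index. So $\rho(\Gamma)$ and $\rho(N)$ are dense in $G$. The closure of $\rho(\Lambda_0)$ is normalised by $\rho(\Gamma)$, hence it is normal in $G$. It therefore contains $\rho(N)$, and so it equals $G$.

Part \eqref{C:dense2}: set $K:=\Gamma\cap N$. Let $q:\Mod_g\to Q$ be a simple quotient with $q(K)\neq 1$, so that $q(K)=Q$. The subgroup $q(\Lambda_0)$ is normal because $q(\Gamma)=Q$, and it is non-trivial because $q(N)=Q$. Hence it is all of $Q$.
\end{proof}

For a prime $p\geq5$, the $\mathrm{SO}(3)$ quantum representation of level $p$ has dense image in the projective unitary group \cite{LW}. By part \eqref{C:dense1}, the same is true of its restriction to $\Lambda$. This is a case of a question of Funar on the density of irreducible subgroups \cite[Sec.~2.3]{Fun}. Concerning part \eqref{C:dense2}, note that $\Mod_g$ has infinitely many finite simple quotients \cite{MR}.

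\begin{cor}\label{C:index}
Let $\mathcal B\to S$ be a dominant morphism of smooth varieties with irreducible general fibre $B$. Let $m:\mathcal B\to M_g^\circ$ be a dominant morphism which is non-constant on $B$. Assume that the general fibre of $m$ has fewer than $2^{g-1}(2^g-1)$ irreducible components. Then the monodromy group of $B$ is a normal subgroup of finite index in $\Mod_g$.

In particular, this holds for the general fibre of a dominant rational map $M_g\dashrightarrow S$, provided that this fibre is irreducible and of positive dimension.
\end{cor}
\begin{proof}
Every proper subgroup of $\Mod_g$ has index at least $2^{g-1}(2^g-1)$, by \cite{BGP}. Hence $\pi_1(\mathcal B)\to\Mod_g$ is surjective by Fact \ref{F:pi}\eqref{F:pi3}.

After shrinking $S$, the morphism $\mathcal B\to S$ is a smooth topological bundle and $m$ is non-constant on all its fibres. These fibres then share one monodromy group, which is normal in $\Mod_g$. Since $m$ is dominant, one of them contains a very general curve. We conclude by Theorem \ref{T:sh}\eqref{T:sh2}. For the last assertion, take $\mathcal B$ to be a suitable open subset of $M_g^\circ$.
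\end{proof}

Some bound on the fibres of $m$ is needed, at least in low genus. In the following example $m$ has degree $2^{2g}-1$.

\begin{example}\label{E:Prym}
Let $g=3,4$ or $5$. Let $R_g^\circ\to M_g^\circ$ be the finite \'etale cover parametrising connected \'etale double covers, and let $\Gamma\subset\Mod_g$ be the corresponding subgroup. The Prym map $R_g^\circ\to A_{g-1}$ is induced by a holomorphic map from $\mathcal T_g$ to the Siegel space. This map is equivariant for a homomorphism
$$\rho:\Gamma\to\operatorname{PSp}_{2g-2}(\bbZ).$$
The image of $\rho$ is infinite. Indeed, the twist along a curve whose preimage consists of two curves with connected complement acts as a non-trivial transvection.

For these values of $g$ we have $\dim A_{g-1}=g(g-1)/2<3g-3$. So a point of $R_g^\circ$ above a very general curve lies on a curve contracted by the Prym map. The normalisation of this curve carries a non-isotrivial family with a very general fibre. Its monodromy group $\Lambda\subseteq\Gamma$ fixes a point of the Siegel space, so $\rho(\Lambda)$ is finite. Thus $\Lambda$ has infinite index in $\Mod_g$, although its normal closure has finite index by Theorem \ref{T:sh}.
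\end{example}

\begin{thebibliography}{GKM02}

\bibitem[AC87]{AC} E.~Arbarello, M.~Cornalba, \emph{The Picard groups of the moduli spaces of curves}, Topology \textbf{26} (1987), 153--171.

\bibitem[ACG11]{ACG} E.~Arbarello, M.~Cornalba, P.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[BGP14]{BGP} A.~J.~Berrick, V.~Gebhardt, L.~Paris, \emph{Finite index subgroups of mapping class groups}, Proc. Lond. Math. Soc. \textbf{108} (2014), 575--599.

\bibitem[Cam94]{Cam} F.~Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France \textbf{122} (1994), 255--284.

\bibitem[DGO17]{DGO} F.~Dahmani, V.~Guirardel, D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[EF21]{EF1} P.~Eyssidieux, L.~Funar, \emph{Orbifold K\"ahler groups related to mapping class groups}, arXiv:2112.06726.

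\bibitem[EF25]{EF2} P.~Eyssidieux, L.~Funar, \emph{Algebro-geometric subgroups of mapping class groups}, arXiv:2503.22470.

\bibitem[FM12]{FM} B.~Farb, D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fun20]{Fun} L.~Funar, \emph{On mapping class group quotients by powers of Dehn twists and their representations}, arXiv:2009.05961.

\bibitem[GKM02]{GKM} A.~Gibney, S.~Keel, I.~Morrison, \emph{Towards the ample cone of $\overline M_{g,n}$}, J. Amer. Math. Soc. \textbf{15} (2002), 273--294.

\bibitem[Hai10]{Hai} R.~Hain, \emph{Monodromy of codimension-one sub-families of universal curves}, arXiv:1006.3785.

\bibitem[Har83]{Har} J.~Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. \textbf{72} (1983), 221--239.

\bibitem[Kol93]{Kol1} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993), 177--215.

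\bibitem[Kol95]{Kol2} J.~Koll\'ar, \emph{Shafarevich maps and automorphic forms}, Princeton University Press, 1995.

\bibitem[LW05]{LW} M.~Larsen, Z.~Wang, \emph{Density of the $SO(3)$ TQFT representation of mapping class groups}, Comm. Math. Phys. \textbf{260} (2005), 641--658.

\bibitem[MR12]{MR} G.~Masbaum, A.~W.~Reid, \emph{All finite groups are involved in the mapping class group}, Geom. Topol. \textbf{16} (2012), 1393--1411.

\bibitem[Nor83]{Nor} M.~V.~Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem[Ver76]{Ver} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. \textbf{36} (1976), 295--312.

\end{thebibliography}

\end{document}
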